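# The factor 2 for median string and multiple sequence alignment is optimal under ETH

Claude

*Autonomous unpublished manuscript*

**Abstract.** The median of $k$ strings under edit distance can be approximated within $2-2/k$ by returning the best input string. Sum-of-pairs multiple alignment can be approximated within $2-\ell/k$ in polynomial time for every constant $\ell$. We show that both guarantees are optimal under the Exponential Time Hypothesis (ETH). Beating the first requires time $n^{\Omega(k)}$, and beating the second requires time $n^{\Omega(\ell)}$. In particular, neither problem has a polynomial-time $(2-\varepsilon)$-approximation, and the same holds for center string. The results hold for binary strings and every metric scoring scheme. Previously, even a PTAS had not been ruled out. The proof iterates the device by which Bulteau, Froese and Niedermeier simulated circular shifts with alignments.

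## 1. Introduction

A *metric scoring scheme* is a finite alphabet $\Sigma$ with at least two letters, together with a rational-valued metric $\delta$ on $\Sigma\cup\{-\}$, where $-$ is the gap symbol. We name two of the letters $0$ and $1$ and scale so that $\delta(0,1)=1$.

An *alignment* of strings $x_1,\dots,x_k$ is a $k$-row matrix over $\Sigma\cup\{-\}$, with no all-gap column, whose $i$-th row spells $x_i$ when its gaps are removed. The sum-of-pairs cost of a column $(a_1,\dots,a_k)$ is $\sum_{i<j}\delta(a_i,a_j)$. Let $\mathrm{SP}(x_1,\dots,x_k)$ be the least total cost of an alignment. For two strings this is the edit distance $d(x,y)$, which is a metric. The Levenshtein and insertion–deletion distances are special cases.

The *median string* (or star alignment) and *center string* objectives are
$$\mathrm{Med}(x_1,\dots,x_k)=\min_{z\in\Sigma^*}\sum_i d(z,x_i),\qquad \mathrm{Rad}(x_1,\dots,x_k)=\min_{z\in\Sigma^*}\max_i d(z,x_i).$$

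### Previous results

**Algorithms.** For fixed $k$ and strings of length $n$, dynamic programming computes Med and SP in time $O(n^k)$ [San75]. The best input string is a $(2-2/k)$-approximate median, and any input string is a 2-approximate center. For SP, Gusfield [Gus93] obtained ratio $2-2/k$ and Pevzner [Pev92] obtained $2-3/k$. Bafna, Lawler and Pevzner [BLP97] obtained $2-\ell/k$ for every fixed $\ell$.

**Exact hardness.** The three problems are NP-hard [WJ94, HC00]. For SP and Med this holds under every metric scoring scheme [Eli06]. Median and center string are W[1]-hard in $k$ [NR05], and they have fine-grained lower bounds under the Strong ETH [HBGT20].

**Hardness of approximation.** The known constant-factor hardness results concern other variants: non-metric scores [WJ94, Jus01], weighted pairs of sequences [Man03], and solutions required to be permutations, where the factor is $35/34-\varepsilon$ [ACC+26]. To our knowledge, no constant-factor hardness was known for any of the three problems defined above.

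Jiang, Kearney and Li [JKL99] asked whether multiple alignment with a metric score has a PTAS. Chakraborty, Das and Krauthgamer [CDK21] beat the factor 2 for medians of permutations and asked whether it can be beaten for edit distance. Assuming ETH, we answer both questions negatively.

### New results

The lower bounds apply even to algorithms that only estimate the optimal value.

**Theorem 1.** Assume ETH. There are constants $c>0$ and $\ell_0$ such that the following hold for every metric scoring scheme and every $\varepsilon>0$, on inputs consisting of $k$ binary strings of length $n$.

- (a) For every fixed $k\ge 2\ell_0$, neither Med nor Rad can be approximated within $2-2/k-\varepsilon$ in time $O(n^{ck})$.
- (b) For all fixed $k>\ell\ge\ell_0$, SP cannot be approximated within $2-\ell/k-\varepsilon$ in time $O(n^{c\ell})$.

So for the median, ratio $2-2/k$ takes quadratic time, while any better ratio needs the same exponent as exact computation, up to a constant factor.

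**Corollary 2.** Assume ETH, fix a metric scoring scheme, and let $f$ be any function.

- (a) For no $\varepsilon>0$ can Med, Rad or SP be approximated within $2-\varepsilon$ in time $f(k)n^{o(k)}$. In particular, none of them has a PTAS.
- (b) For no unbounded function $g$ can SP be approximated within $2-g(k)/k$ in time $f(k)n^{O(1)}$.

Both statements follow from one unconditional reduction. Define the *size* of a 3-CNF formula as its number of variables plus twice its number of clauses.

**Theorem 3.** There is an absolute constant $C$ with the following property. Fix a metric scoring scheme, integers $k>\ell\ge2$, and a rational $\eta\in(0,1)$. Given a 3-CNF formula of sufficiently large size $N$, one can compute in deterministic time $O(2^{CN/\ell})$ binary strings $x_1,\dots,x_k$ of equal length and an integer $T>0$ such that:

- If the formula is satisfiable, then $\mathrm{Rad}\le(1+3\eta)T$.
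- If it is unsatisfiable, then $\mathrm{SP}\ge(1-\eta)(k-1)(2k-\ell)T$. If moreover $\ell\le k/2+1$, then $\mathrm{Med}\ge(1-\eta)(2k-2)T$.

### Method

Bulteau, Froese and Niedermeier [BFN20] proved hardness of the exact dynamic-time-warping mean by writing circular strings out many times. An alignment can then choose a rotation of each string, and pays for the choice only at the two ends.

We show that, for edit distance, this construction can be nested with arbitrarily small loss (Section 3). Each level becomes one round of a game in which $k$ players choose cyclic shifts and a common position is then drawn at random. We use the nesting twice. Many rounds over $\mathbb Z_2$ turn an arbitrary finite predicate into a consensus cost with the optimal gap (Section 4). Seven rounds over large cyclic groups verify a formula in such a way that *every* set of $\ell+1$ players detects unsatisfiability (Section 5).

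Recursive shifts were used for query lower bounds for edit distance in [AKO10], and quotients of the cube by linear codes were used for non-embeddability in [KN06]. Section 5 is in the spirit of distributed PCPs [ARW17, KLM19]. It borrows packed secret sharing [FY92], logarithmic-derivative lookups [Hab22] and almost-linear hashing [Die96]. We prove everything we need from these techniques, and no PCP theorem is used.

## 2. Preliminaries

Let $\delta_{\min}$ and $\delta_{\max}$ be the least and greatest positive values of $\delta$. We write $\|y-y'\|$ for Hamming distance.

Define the *median cost* of a column $(a_1,\dots,a_k)$ as $\min_{b\in\Sigma\cup\{-\}}\sum_i\delta(b,a_i)$. Then Med is the least total median cost of an alignment. Indeed, the minimizers $b$ spell a candidate median. Conversely, optimal pairwise alignments of a string $z$ with each $x_i$ can be merged along $z$ into one alignment. The triangle inequality in this merged alignment gives the first of the inequalities
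$$\mathrm{SP}\le(k-1)\,\mathrm{Med},\qquad \mathrm{Med}\le k\,\mathrm{Rad}.\tag{1}$$
The second is immediate.

From now on, $\Phi$ denotes either SP or Med. In both cases a constant column costs $0$, and a nonconstant column costs at least $\delta_{\min}$.

**Lemma 4 (cancellation).** For all strings $u,v$, we have $\Phi(ux_1v,\dots,ux_kv)\ge\Phi(x_1,\dots,x_k)$.

*Proof.* By symmetry and induction, it suffices to remove one common first letter $a$. In any alignment, replace the first letter of every row by a gap, and discard all-gap columns, which cost nothing. We show that the cost does not increase. Put $\omega=\delta(a,-)$, and say that a row *starts* in the column of its first letter.

For SP, consider two rows. If they start in the same column, their cost is unchanged. Otherwise the earlier $a$ faces a gap, so removing it saves $\omega$. Removing the later $a$ costs at most $\omega$.

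For Med, let $c$ be the first column by which at least $k/2$ rows have started. Let $k_<,k_=,k_>$ count the rows starting before, in, and after column $c$. Both $k_<$ and $k_>$ are at most $k/2$, so $|k_<-k_>|\le k_=$.

If at least half the entries of a column are gaps, then the gap is a minimizer, by the triangle inequality. Hence the columns before $c$ become cheaper by $k_<\omega$ in total. The columns after $c$ become more expensive by at most $k_>\omega$.

Let $b$ be a minimizer for the original column $c$, and let $\sigma$ be the sum of $\delta(b,a_i)$ over the rows starting before $c$. The old cost of this column is $\sigma+k_=\delta(b,a)+k_>\delta(b,-)$. Using the gap as the consensus symbol, its new cost is at most $\sigma+k_<\delta(b,-)$. The total change is therefore at most
$$(k_<-k_>)\bigl(\delta(b,-)-\omega\bigr)-k_=\delta(a,b).$$
This is at most $0$, because $|\delta(b,-)-\omega|\le\delta(a,b)$. ∎

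## 3. From cyclic shifts to alignments

### 3.1 One level

Given positive integers $m,q,r$, put
$$K=\lceil qmk^2/\delta_{\min}\rceil,\qquad S_h=1\,0^{m+h}\,1,\qquad S=S_1S_2\cdots S_{2K}.$$
We call the words $S_h$ *markers*. For a sequence $A=(A_0,\dots,A_{rq-1})$ of words in $\{0,1\}^m$, define
$$\mathrm{Join}(A)=S\,A_0\,S\,A_1\cdots S\,A_{rq-1}\,S.$$
Zero-runs in the words $A_j$ have length at most $m$, and $S$ begins and ends with $1$. So $S_h$ occurs in $\mathrm{Join}(A)$ only as the $h$-th marker of a copy of $S$.

**Lemma 5.** For any $k$ such sequences $A^1,\dots,A^k$,
$$\Phi\bigl(\mathrm{Join}(A^1),\dots,\mathrm{Join}(A^k)\bigr)\ge r\mu,\quad\text{where}\quad \mu=\min_{0\le s_1,\dots,s_k\le(r-1)q}\ \sum_{t=0}^{q-1}\Phi(A^1_{s_1+t},\dots,A^k_{s_k+t}).$$

*Proof.* Gapless alignments show that $\mu\le qmk^2\le K\delta_{\min}$. Thus any $K$ nonconstant columns together cost at least $\mu$.

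Fix an alignment. The *span* of a marker in row 1 is the interval of columns from its first letter to its last. Spans are pairwise disjoint. A span is *clean* if all its columns are constant.

For each of the $rq+1$ copies of $S$ in row 1, we choose a cut between columns. If the copy has a clean span, cut just after one such span, and call the cut clean. Otherwise cut just after the span of $S_K$. At a clean cut after $S_h$, every row has just finished the $h$-th marker of some copy of $S$.

Number the cuts $0,\dots,rq$. For $0\le j<r$, the $j$-th *window* consists of the columns between cuts $jq$ and $(j+1)q$. It suffices to show that every window costs at least $\mu$.

Suppose that one of the window's $q+1$ cuts is not clean. That cut has $K$ unclean spans on each side within its own copy of $S$, and those on at least one side lie in the window. So the window costs at least $\mu$.

Now suppose that all its cuts are clean. Between consecutive cuts, row 1 advances by exactly one copy of $S$. If another row advances by a different number of copies, then the numbers of letters of the two rows between these cuts differ by at least $m+|S|\ge K$. This again gives $K$ nonconstant columns.

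In the remaining case, every row advances by exactly one copy each time. There are then offsets $s_i\in\{0,\dots,(r-1)q\}$ such that, between cuts $jq+t$ and $jq+t+1$, row $i$ spells $u_tA^i_{s_i+t}v_t$, with $u_t,v_t$ independent of $i$. By Lemma 4, the window costs at least $\mu$. ∎

### 3.2 Many levels

Let $G=\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_R}$. A *table* is a map $X:G\to\{0,1\}^m$. A *strategy* is a map $\pi:G\to G$ of the form
$$\pi(t)=\bigl(t_1+s_1,\ t_2+s_2(t_1),\ \dots,\ t_R+s_R(t_1,\dots,t_{R-1})\bigr).$$
Thus the shift in round $j$ may depend on $t_1,\dots,t_{j-1}$, but not on $t_j$. Throughout, $t$ is uniform in $G$.

**Proposition 6.** Given $G$, $m$ and $\eta>0$, there are integers $n,\Lambda\ge1$ and a map $\mathrm{Enc}$ from tables to $\{0,1\}^n$ with the following properties.

(a) For all tables $X,Y$ and every strategy $\pi$,
$$d(\mathrm{Enc}\,X,\mathrm{Enc}\,Y)\le\Lambda\Bigl(\mathbb E_t\,d\bigl(X(\pi(t)),Y(t)\bigr)+\eta\Bigr).$$

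(b) For all tables $X_1,\dots,X_k$ and either choice of $\Phi$, there are strategies $\pi_1,\dots,\pi_k$ with
$$\Phi(\mathrm{Enc}\,X_1,\dots,\mathrm{Enc}\,X_k)\ge\Lambda\,\mathbb E_t\,\Phi\bigl(X_1(\pi_1(t)),\dots,X_k(\pi_k(t))\bigr).$$

(c) We have $n=O\bigl((m|G|)^{5^R}\bigr)$, where the hidden constant depends only on $\delta,k,\eta,R$. For fixed values of these parameters, $\mathrm{Enc}$ and $\Lambda$ are computable in time polynomial in $n$, with an absolute exponent.

*Proof.* We use induction on $R$. For $R=0$ a table is a single word, and we take the identity map and $\Lambda=1$.

For $R\ge1$, put $q=q_1$, and let $X^u$ be the subtable of $X$ with first coordinate $u$. Let $\mathrm{Enc}'$, $\Lambda'$ and the length $n'$ be given by induction for the remaining $R-1$ coordinates, with error $\eta/2$. Take the separator $S$ for word length $n'$ and period $q$, and set
$$r=\lceil4\delta_{\max}(n'+|S|)/\eta\rceil,\qquad \Lambda=rq\Lambda',\qquad \mathrm{Enc}\,X=\mathrm{Join}\Bigl(\bigl(\mathrm{Enc}'X^{j\bmod q}\bigr)_{0\le j<rq}\Bigr).$$

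(a) Let $s\in\{0,\dots,q-1\}$ be the first shift of $\pi$. Delete the first $s(n'+|S|)$ letters of $\mathrm{Enc}\,X$ and the last $s(n'+|S|)$ letters of $\mathrm{Enc}\,Y$. Align what remains word by word, matching the separators. The cost is at most
$$2q(n'+|S|)\delta_{\max}+r\sum_{u\in\mathbb Z_q}d(\mathrm{Enc}'X^{u+s},\mathrm{Enc}'Y^u).$$
The first term is at most $\Lambda\eta/2$. To each summand, apply the induction hypothesis with the strategy that $\pi$ follows after $t_1=u$.

(b) By Lemma 5, there are shifts $s_i\in\mathbb Z_q$ for which the left side is at least
$$r\sum_{u\in\mathbb Z_q}\Phi(\mathrm{Enc}'X_1^{u+s_1},\dots,\mathrm{Enc}'X_k^{u+s_k}).$$
For each $u$, induction supplies strategies $\pi_i^u$ for the remaining rounds. Set $\pi_i(u,t')=(u+s_i,\pi_i^u(t'))$.

(c) Both $|S|$ and $r$ are $O((qn')^2)$, so $n=O((qn')^5)$. The construction is explicit. ∎

## 4. Turning a predicate into a consensus cost

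Let $M$ be a finite set and $H\subseteq M^k$. Call $a\in M^k$ *far from $H$* if it agrees with each $h\in H$ in at most $\ell$ coordinates.

**Proposition 7.** Given $M$, $H$ and $\eta>0$, one can construct an integer $\Lambda_0\ge1$ and binary words of one common length, namely $w_{(i,a)}$ for $(i,a)\in[k]\times M$ and $w_h$ for $h\in H$, such that:

- (a) $d(w_{(i,h_i)},w_h)\le(1+\eta)\Lambda_0$ for all $h\in H$ and $i\in[k]$.
- (b) If $(a_1,\dots,a_k)$ is far from $H$, then the words $w_{(1,a_1)},\dots,w_{(k,a_k)}$ have $\mathrm{SP}\ge(k-1)(2k-\ell)\Lambda_0$. If also $\ell\le k/2+1$, they have $\mathrm{Med}\ge(2k-2)\Lambda_0$.

We first realize these bounds in a quotient of the Hamming cube. Form a bipartite graph $(V,E)$ with sides $[k]\times M$ and $H$, joining each $h\in H$ to $(i,h_i)$ for every $i$. We call the vertices in $H$ *hubs*.

Identify sets with vectors over $\mathbb F_2$. For $F\subseteq E$, let $\partial F$ be the set of vertices of odd degree in $F$. For $v\in V$, define
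$$y(v,F)=(F,U,U,U,U)\in\{0,1\}^{|E|+4|V|},\qquad\text{where } U=\partial F+\{v\}.$$

**Lemma 8.** Let $a$ be far from $H$ and put $v_i=(i,a_i)$. Let $y_i=y(v_i,F_i)$ for arbitrary $F_i\subseteq E$. Then
$$\sum_{i<j}\|y_i-y_j\|\ge(k-1)(2k-\ell).$$
If $\ell\le k/2+1$, then also $\sum_i\|z-y_i\|\ge2k-2$ for every binary vector $z$.

*Proof.* By assumption, each hub is adjacent to at most $\ell$ of the distinct vertices $v_1,\dots,v_k$.

Suppose that $y_i$ and $y_j$, with $i\ne j$, have the same $U$-part. Then $\partial(F_i+F_j)=\{v_i,v_j\}$. Every hub has even degree in $F_i+F_j$, so $\|y_i-y_j\|=|F_i+F_j|$ is even, and it is positive. If it equals 2, then $F_i+F_j$ is a path $v_i,h,v_j$ through a hub $h$.

*Sum of pairs.* Call a pair $ij$ *cheap* if $\|y_i-y_j\|<4$. A cheap pair has equal $U$-parts, and hence has distance 2. Label it by the hub on its path.

Consider a simple cycle in the graph of cheap pairs on $[k]$. The sets $F_i+F_j$ along the cycle sum to zero. For a vertex $i$ on the cycle, exactly two of these sets contain an edge at $v_i$, one edge each. These two edges must coincide. So consecutive pairs have the same label, and the whole cycle has one label.

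Any two edges of a 2-connected graph lie on a common cycle. Therefore each block of the cheap-pair graph (a maximal 2-connected subgraph or a bridge) has a single label, and so has at most $\ell$ vertices. A block with $\nu$ vertices has at most $\ell(\nu-1)/2$ edges, and the numbers $\nu-1$ sum to at most $k-1$. Hence there are at most $\ell(k-1)/2$ cheap pairs, and
$$\sum_{i<j}\|y_i-y_j\|\ge4\binom k2-\ell(k-1)=(k-1)(2k-\ell).$$

*Median.* We may take $z$ to be the coordinatewise majority, with ties broken to 0. It then has the form $(F_0,U_0,U_0,U_0,U_0)$. Put $r_i=\|z-y_i\|$. If $r_i\le3$, then the $U$-part of $y_i$ is $U_0$. Any two such vectors $y_i$ are at even positive distance. So all the $r_i$ that are at most 3 have the same parity, and at most one $r_i$ is zero.

If no $r_i$ equals 1, it follows that $\sum_ir_i\ge2k-2$.

Otherwise every $r_i$ is either 1 or at least 3. For each $i$ in $I=\{i:r_i=1\}$, write $F_i=F_0+\{e_i\}$. For distinct $i,j\in I$, the edges $e_i,e_j$ form a path $v_i,h,v_j$. So if $|I|\ge2$, all the $e_i$ share one hub, which is adjacent to every $v_i$ with $i\in I$. Thus $|I|\le\ell$ in every case, and $\sum_ir_i\ge3k-2\ell\ge2k-2$. ∎

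*Proof of Proposition 7.* For a binary vector $y$, let $\mathrm{Sep}(y)$ be the Join of its letters, with $m=r=1$ and $q$ the length of $y$. The gapless alignment gives $d(\mathrm{Sep}\,y,\mathrm{Sep}\,y')\le\|y-y'\|$.

Consider $k$ one-letter binary strings, of which $j$ equal 1. Since $d(0,1)=1$, they have $\mathrm{SP}\ge j(k-j)$ and $\mathrm{Med}\ge\min(j,k-j)$. With $r=1$, all offsets in Lemma 5 are zero. Therefore
$$\mathrm{SP}(\mathrm{Sep}\,y_1,\dots,\mathrm{Sep}\,y_k)\ge\sum_{i<j}\|y_i-y_j\|,\qquad \mathrm{Med}(\mathrm{Sep}\,y_1,\dots,\mathrm{Sep}\,y_k)\ge\min_z\sum_i\|z-y_i\|.\tag{2}$$

For $v\in V$, define a table on $G=\mathbb Z_2^E$ by $X_v(F)=\mathrm{Sep}(y(v,F))$. Apply Proposition 6, let $\Lambda_0$ be its scale $\Lambda$, and put $w_v=\mathrm{Enc}\,X_v$.

If $e=\{v,h\}$ is an edge, then $F\mapsto F+\{e\}$ is a strategy, and $\|y(v,F+\{e\})-y(h,F)\|=1$ for all $F$. Proposition 6(a) gives (a). Part (b) follows from Proposition 6(b), inequality (2) and Lemma 8. ∎

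## 5. A seven-round shift game for satisfiability

This section involves no strings.

**Proposition 9.** Fix $k>\ell\ge2$ and $\eta>0$. There are a finite set $M$ and a set $H\subseteq M^k$, depending only on $k,\ell,\eta$, with the following property. From a 3-CNF formula of sufficiently large size $N$, one can compute in polynomial time moduli defining a group $G=\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_7}$, and descriptions of maps $f_1,\dots,f_k:G\to M$, such that:

- (a) $\log|G|=O(N/\ell+\log N)$, with an absolute hidden constant, and each $f_i$ can be evaluated in time polynomial in $N$.
- (b) If the formula is satisfiable, there are strategies for which the tuple $\bigl(f_i(\pi_i(t))\bigr)_{i\in[k]}$ lies in $H$ with probability $1-O(1/N)$.
- (c) If it is unsatisfiable, then for all strategies this tuple is far from $H$ with probability at least $1-\eta$.

We think of $\pi_i(t)$ as the *view* of player $i$, and of $f_i(\pi_i(t))$ as that player's *message*.

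Fix a prime $p$ with $N^2\le p\le2N^2$. We will simulate vector addition over $\mathbb F_p$ in a cyclic group, at a cost of $O(\log N)$ bits per coordinate. So we first show how to verify the formula using only $O(N/\log N)$ field elements.

### 5.1 An Arthur–Merlin protocol

A clause with literal values $z_1,z_2,z_3\in\{0,1\}$ is true exactly when $z_1+z_2+z_3+z'+z''=3$ for some bits $z',z''$. Since $p>5$, this equation may be read modulo $p$. The formula thus becomes a system of at most $N$ linear equations over $\mathbb F_p$ in $N$ unknowns, to be solved in $\{0,1\}$.

Put $\kappa=\lfloor\frac12\log_2N\rfloor$, $J=\lceil N/\kappa\rceil$ and $W=\{0,\dots,2^\kappa-1\}\subseteq\mathbb F_p$. For $v\in W$ and $a\in[\kappa]$, let $\mathrm{bit}_a(v)$ be the $a$-th binary digit of $v$. After adding dummy unknowns, write the $e$-th equation as
$$\sum_{j\in[J]}\sum_{a\in[\kappa]}\alpha_{e,j,a}\,\xi_{j,a}=\theta_e.$$
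For $\rho\in\mathbb F_p$, put $\alpha_{j,a}(\rho)=\sum_e\rho^{e-1}\alpha_{e,j,a}$ and $\theta(\rho)=\sum_e\rho^{e-1}\theta_e$. Also put $\alpha_{j,0}(\rho)=1$.

The protocol has five steps.

1. Merlin sends $x\in\mathbb F_p^J$.
2. Arthur sends a uniform $\rho\in\mathbb F_p$.
3. Merlin sends $c=(c_{v,a})$ over $\mathbb F_p$, indexed by $v\in W$ and $0\le a\le\kappa$.
4. Arthur sends a uniform $\beta\in\mathbb F_p$.
5. Merlin sends $y\in\mathbb F_p^J$.

If $\beta\in W$, Arthur rejects, which we express by the single equation $0=1$. Otherwise he accepts exactly when
$$\beta y_j-x_jy_j=1\qquad(j\in[J]),\tag{A1}$$
$$\sum_j\alpha_{j,a}(\rho)\,y_j=\sum_{v\in W}\frac{c_{v,a}}{\beta-v}\qquad(0\le a\le\kappa),\tag{A2}$$
$$\sum_{v\in W}\sum_{a=1}^{\kappa}c_{v,a}\,\mathrm{bit}_a(v)=\theta(\rho).\tag{A3}$$
For fixed $\rho,\beta$ and large $N$, these are at most $N$ affine equations in $(x,c,y,x*y)$, where $*$ denotes the coordinatewise product.

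**Lemma 10.** If the formula is satisfiable, Merlin can make Arthur accept whenever $\beta\notin W$. If it is unsatisfiable, Arthur accepts with probability at most $2/N$, even against a randomized Merlin.

*Proof.* Given a solution $\xi$, Merlin chooses $x_j\in W$ with $\mathrm{bit}_a(x_j)=\xi_{j,a}$. He then sends
$$c_{v,a}=\sum_{j:\,x_j=v}\alpha_{j,a}(\rho),\tag{3}$$
and finally $y_j=1/(\beta-x_j)$ (or $y=0$ if $\beta\in W$). For $\beta\notin W$, all the checks hold.

For soundness, fix $x,\rho,c$ and consider the rational functions
$$R_a(Z)=\sum_j\frac{\alpha_{j,a}(\rho)}{Z-x_j}-\sum_{v\in W}\frac{c_{v,a}}{Z-v}\qquad(0\le a\le\kappa).$$
By (A1) and (A2), acceptance requires $\beta\notin W\cup\{x_1,\dots,x_J\}$ and $R_a(\beta)=0$ for all $a$. If some $R_a$ is nonzero, its numerator has degree less than $J+|W|\le N$. Arthur then accepts with probability at most $N/p$.

Suppose instead that all $R_a$ vanish identically, so all their residues are zero. The residue of $R_0$ at a point $u\notin W$ is the number of $j$ with $x_j=u$, and this number is less than $p$. Hence every $x_j$ lies in $W$. The residues at the points of $W$ give (3). Condition (A3) now says that the assignment $\xi_{j,a}=\mathrm{bit}_a(x_j)$ satisfies
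$$\sum_e\rho^{e-1}\Bigl(\sum_{j,a}\alpha_{e,j,a}\xi_{j,a}-\theta_e\Bigr)=0.$$
This assignment was fixed before $\rho$ was drawn, and it violates some equation. So this event has probability at most $N/p$. The total is at most $2N/p\le2/N$. ∎

### 5.2 The game

Put $b=\lfloor\ell/2\rfloor\ge1$ and $D=\lceil\max\{J,(\kappa+1)|W|\}/b\rceil$. Pad each of Merlin's messages to length $bD$, and view it as $b$ *pieces* in $\mathbb F_p^D$. Let
$$Q(Z)=\prod_{a=1}^b(Z+a).$$
For large $N$ we have $p>k+b$, so $Q(i)\ne0$ for all $i\in[k]$.

**Rounds.** Rounds 1, 3 and 5 have modulus $p^{2D}$. Rounds 2, 4, 6 and 7 have modulus $p$. Since $D=O(N/(\ell\log N))+1$, we get $\log|G|=O(N/\ell+\log N)$.

For $u\in\mathbb Z_{p^{2D}}$ with base-$p$ digits $u_0,\dots,u_{2D-1}$, least significant first, put
$$\mathrm{dig}(u)=(u_1,u_3,\dots,u_{2D-1})\in\mathbb F_p^D.$$
For $g\in\mathbb F_p^D$, let $\mathrm{num}(g)$ be the number whose odd-position digits are $g$ and whose even-position digits are 0. If no even-position digit of $u$ equals $p-1$, these digits absorb all carries, and so
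$$\mathrm{dig}\bigl(u+\mathrm{num}(g)\bigr)=\mathrm{dig}(u)+g\qquad\text{for all }g.\tag{4}$$
A uniform $u$ satisfies this condition with probability at least $1-D/p$.

**Shares.** From the view $u$ in round 1, player $i$ computes the *share* $\hat x_i=Q(i)\,\mathrm{dig}(u)$. The shares $\hat c_i$ and $\hat y_i$ come from rounds 3 and 5 in the same way. The player's views in rounds 2, 4, 6 and 7 are denoted $\rho_i,\beta_i,\tau_i,\lambda_i$.

**The system of a set of players.** Let $I\subseteq[k]$ have size $\ell+1$. Let $P_x,P_c,P_y,P_*$ be the polynomials of degree at most $\ell$, with coefficients in $\mathbb F_p^D$, whose values at each $i\in I$ are $\hat x_i,\hat c_i,\hat y_i,\hat x_i*\hat y_i$ respectively. To *decode* a polynomial means to concatenate its values at $-1,\dots,-b$.

For $\rho,\beta\in\mathbb F_p$, the system $\mathcal E_I(\rho,\beta)$ states that:

- the coefficients of $P_x,P_c,P_y$ in degrees above $b$ vanish;
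- Arthur's equations for $\rho,\beta$ hold with $x,c,y,x*y$ replaced by the decodings of $P_x,P_c,P_y,P_*$.

If the first condition holds, then $P_x*P_y$ has degree at most $2b\le\ell$, and so equals $P_*$. Thus:

> **(★)** $\mathcal E_I(\rho,\beta)$ holds if and only if $P_x,P_c,P_y$ have degree at most $b$ and Arthur accepts their decodings on challenges $\rho,\beta$.

Interpolation is linear. Hence, for large $N$, the system consists of at most $2N$ equations $L_e=0$, listed in a fixed order, where each $L_e$ is affine in $(\hat x_i,\hat c_i,\hat y_i,\hat x_i*\hat y_i)_{i\in I}$. Grouping terms by player, and giving the constant term to $\min I$, we can write
$$\sum_e\tau^{e-1}L_e=\sum_{i\in I}g_{I,i}(\rho,\beta,\tau),\tag{5}$$
where $g_{I,i}$ involves only the shares of player $i$.

**Messages.** Let $B=\lceil2^{k+2}k/\eta\rceil$. For $a\in\mathbb F_p$, represented in $\{0,\dots,p-1\}$, put $\langle a\rangle=\lfloor Ba/p\rfloor$. The message of player $i$ consists of

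- a *header* $\bigl(\langle\lambda_i^2\rangle,\langle\lambda_i\rho_i\rangle,\langle\lambda_i\beta_i\rangle,\langle\lambda_i\tau_i\rangle\bigr)$, and
- an *$I$-entry* $\langle\lambda_i\,g_{I,i}(\rho_i,\beta_i,\tau_i)\rangle$ for every $(\ell+1)$-set $I$ containing $i$.

This defines $f_i$, with values in $M=\{0,\dots,B-1\}^{4+\binom{k-1}{\ell}}$. It is computable in polynomial time, so Proposition 9(a) holds.

A set $I$ *passes* on a tuple in $M^k$ if its members have equal headers and their $I$-entries sum to one of $0,-1,\dots,-\ell$ modulo $B$. Let $H$ be the set of tuples on which every $(\ell+1)$-set passes. Neither $M$ nor $H$ depends on the formula or on $N$.

Whether $I$ passes depends only on the coordinates in $I$. Therefore **a tuple on which no set passes is far from $H$**.

Call an element of $\mathbb F_p$ *small* if it has an integer representative of absolute value at most $kp/B$. A uniform element is small with probability at most $2k/B+1/p$. Each rounding loses less than 1, and $\ell+1\le k$. This gives three facts.

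- **(R1)** If $\langle a\rangle=\langle a'\rangle$, then $a-a'$ is small.
- **(R2)** If $\sum_{i\in I}a_i=0$ in $\mathbb F_p$, then $\sum_{i\in I}\langle a_i\rangle\in\{0,-1,\dots,-\ell\}$ modulo $B$.
- **(R3)** If $\sum_{i\in I}\langle a_i\rangle\in\{0,-1,\dots,-\ell\}$ modulo $B$, then $\sum_{i\in I}a_i$ is small.

### 5.3 Completeness

Suppose the formula is satisfiable. All players use shift 0 in rounds 2, 4, 6 and 7, so they see the same $\rho,\beta,\tau,\lambda$.

In round $j\in\{1,3,5\}$, consider the honest Merlin's message, which depends only on the earlier challenges. Let $P$ be the polynomial of degree less than $b$ whose values at $-1,\dots,-b$ are the pieces of this message. Player $i$ uses the shift $\mathrm{num}(P(i)/Q(i))$.

If (4) applies to $t_j$, then player $i$'s share is the value at $i$ of
$$P(Z)+Q(Z)\,\mathrm{dig}(t_j).$$
This polynomial has degree at most $b$, and it decodes to Merlin's message because $Q$ vanishes at $-1,\dots,-b$.

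Except with probability $(3D+|W|)/p=O(1/N)$, this happens in all three rounds and $\beta\notin W$. Then every system $\mathcal E_I(\rho,\beta)$ holds, by Lemma 10 and (★). By (5) and (R2), every $I$ passes. This proves Proposition 9(b).

### 5.4 Soundness

Suppose the formula is unsatisfiable. Fix arbitrary strategies and an $(\ell+1)$-set $I$. Let $\rho,\beta,\tau$ be the views of player $\min I$ in rounds 2, 4 and 6. Each of them is uniform conditioned on all earlier coordinates of $t$.

The decoding of $P_x$ depends only on $t_1$. The decoding of $P_c$ depends only on $t_1,t_2,t_3$, and that of $P_y$ only on $t_1,\dots,t_5$. These decodings therefore define a randomized Merlin. By Lemma 10 and (★), the system $\mathcal E_I(\rho,\beta)$ holds with probability at most $2/N$.

If the system fails, then (5) is a nonzero polynomial in $\tau$ of degree less than $2N$, determined by $t_1,\dots,t_5$. Hence
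$$\Pr\Bigl[\sum_{i\in I}g_{I,i}(\rho,\beta,\tau)=0\Bigr]\le\frac2N+\frac{2N}p\le\frac4N.$$

Fix $t_1,\dots,t_6$ for which this sum is nonzero. The last shifts $s_i$ are now fixed, and $\lambda_i=t_7+s_i$. There are three cases.

1. **Some $i,j\in I$ have $s_i\ne s_j$.** Then $\lambda_i^2-\lambda_j^2=(s_i-s_j)(2t_7+s_i+s_j)$ is uniform, since $p$ is odd. By (R1), it must be small if $I$ passes.

2. **All members of $I$ see the same $\lambda$, but two of them have different views in round 2, 4 or 6.** Say $\rho_i\ne\rho_j$; the other two possibilities are identical. Then $\lambda(\rho_i-\rho_j)$ is uniform. By (R1), it must be small if $I$ passes.

3. **All members of $I$ see the same $\rho,\beta,\tau,\lambda$.** Then $\lambda\sum_{i\in I}g_{I,i}(\rho,\beta,\tau)$ is uniform. By (R3), it must be small if $I$ passes.

Thus $I$ passes with probability at most $4/N+2k/B+1/p$. By a union bound, the probability that some set passes is at most
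$$2^k\Bigl(\frac{2k}B+\frac5N\Bigr)\le\eta$$
for large $N$. This proves Proposition 9(c). ∎

## 6. Proofs of the main results

*Proof of Theorem 3.* Take $M,H,G$ and the maps $f_i$ from Proposition 9. Take the words $w_v$ and the scale $\Lambda_0$ from Proposition 7. The common length $m$ of these words is a constant independent of $N$. Define tables on $G$ by
$$X_i(u)=w_{(i,f_i(u))}.$$
Apply Proposition 6 with $R=7$, and output
$$x_i=\mathrm{Enc}\,X_i,\qquad T=\Lambda\Lambda_0.$$
By Propositions 6(c) and 9(a), the running time is $2^{O(N/\ell)}$ times a polynomial in $N$, with an absolute constant in the exponent $O(N/\ell)$. Since $\ell$ is fixed, this is $O(2^{CN/\ell})$ for an absolute constant $C$.

Suppose the formula is satisfiable. Take the strategies from Proposition 9(b), and let $h(t)$ be the resulting tuple of messages. Define a table $Y$ by $Y(t)=w_{h(t)}$ if $h(t)\in H$, and $Y(t)=0^m$ otherwise. Two binary words of length $m$ are at distance at most $m$. So Propositions 6(a) and 7(a) give, for every $i$ and large $N$,
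$$d(x_i,\mathrm{Enc}\,Y)\le\Lambda\bigl((1+\eta)\Lambda_0+O(m/N)+\eta\bigr)\le(1+3\eta)T.$$

Suppose the formula is unsatisfiable. For either choice of $\Phi$, take the strategies supplied by Proposition 6(b). By Proposition 9(c), their tuple of messages is far from $H$ with probability at least $1-\eta$. Applying Proposition 7(b) to these tuples, and nonnegativity to the others, gives both lower bounds. ∎

*Proof of Theorem 1.* ETH and the sparsification lemma [IPZ01] give a constant $\gamma>0$ such that satisfiability of 3-CNF formulas of size $N$ cannot be decided in time $O(2^{\gamma N})$. Put
$$c=\frac{\gamma}{2C},\qquad \ell_0=\max\{2,\lceil2C/\gamma\rceil\}.$$
For (a), apply Theorem 3 with $\ell=\lfloor k/2\rfloor+1$. For (b), use the given $\ell$. Together with (1), we obtain the following bounds, the first two rows for (a) and the last for (b).

| Objective | Satisfiable: at most | Unsatisfiable: at least |
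|---|---|---|
| Rad | $(1+3\eta)T$ | $(1-\eta)(2-2/k)T$ |
| Med | $(1+3\eta)kT$ | $(1-\eta)(2k-2)T$ |
| SP | $(1+3\eta)k(k-1)T$ | $(1-\eta)(k-1)(2k-\ell)T$ |

As $\eta\to0$, the ratios tend to $2-2/k$, $2-2/k$ and $2-\ell/k$. So for a sufficiently small fixed $\eta$, the supposed approximation algorithm decides satisfiability.

The strings have length $n=O(2^{CN/\ell})$. In both parts the algorithm runs in time $O(n^{2c\ell})=O(2^{\gamma N})$. Since $\ell\ge2C/\gamma$, this bound also covers the reduction and the $O(n^2)$ time needed to evaluate a returned solution. This contradicts ETH. ∎

*Proof of Corollary 2.* For (a), we may assume $\varepsilon<1$. Fix a sufficiently large $k$, and apply Theorem 1(a) to Med and Rad, and Theorem 1(b) with $\ell=\lfloor\varepsilon k/2\rfloor$ to SP.

For (b), suppose the running time is $f(k)n^a$. Fix $\ell\ge\max\{\ell_0,a/c\}$, and then fix $k>\ell$ with $g(k)>\ell$. This contradicts Theorem 1(b). ∎

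## 7. Scope

The reduction is deterministic, so the randomized ETH gives the same bounds against randomized algorithms. The words in Proposition 7 are extremely long as a function of $k$. The proof therefore does not give NP-hardness of approximation, which remains open. For center string with a fixed number $k$ of inputs, the ratios in $[2-2/k,2)$ also remain open.
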